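# Finite-time blow-up of the three-dimensional stochastic Yang–Mills equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chandra, Chevyrev, Hairer and Shen constructed local solutions of the renormalised Yang–Mills–Higgs Langevin equation with DeTurck term on $\mathbb T^3$. We show that these solutions are not global. For every non-abelian compact connected structure group and every initial condition, the solution blows up before any given time with positive probability. In particular, the equation has no invariant probability measure. The singularity is that of a harmonic map flow into the structure group.

## 1. Introduction

Let $G\subset U(n)$ be a compact connected **non-abelian** Lie group with Lie algebra $\mathfrak g$. Let $\mathbf V$ be an orthogonal representation of $G$, possibly zero. The Yang–Mills–Higgs Langevin equation for $X=(A,\Phi)$, with values in $\mathfrak g^3\oplus\mathbf V$, is the limit as $\varepsilon\to0$ of

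$$\partial_tX^\varepsilon=\Delta X^\varepsilon+\mathcal N(X^\varepsilon)+C^\varepsilon X^\varepsilon+\chi^\varepsilon*\xi\quad\text{on }\mathbb T^3,\qquad X^\varepsilon(0)=X_0.\tag{1.1}$$

Here $\xi$ is space-time white noise, $\chi^\varepsilon$ is a mollifier, and $\mathcal N(X)$ has the form $X\partial X+X^3$. For $\mathbf V=0$,

$$\mathcal N(A)_i=[A_j,\,2\partial_jA_i-\partial_iA_j+[A_j,A_i]].$$

The operator $C^\varepsilon$ is the gauge covariant renormalisation of [CCHS24], with arbitrary Higgs mass. Its Yang–Mills part is unique by [CS26]. The limit $X$ lives in a metric space $(\mathcal S,\Sigma)$ up to a blow-up time $\zeta(X_0)\in(0,\infty]$. We write $\Sigma(X)=\Sigma(X,0)$. Gauge transformations act by

$$g\cdot X=(gAg^{-1}-\nabla g\,g^{-1},\ g\Phi).$$

### Previous results

Local solutions were constructed in [CCHS22] in two dimensions and in [CCHS24] in three. Both papers leave open whether blow-up occurs. The question has two forms, one for the SPDE and one for the induced process on gauge orbits.

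In two dimensions the orbit process is global. This is due to Chevyrev and Shen [CS23] for pure Yang–Mills, and to Bringmann, Cao, Hairer and Zhao [BCHZ] with a Higgs field. In three dimensions, to my knowledge, neither form of the question had been decided for any non-abelian group.

Without noise, pure gauge solutions evolve by the harmonic map flow. Bringmann and Cao [BC, §1.2.1] point out that one may therefore expect deterministic blow-up. In dimension three, blow-up of the harmonic map flow is classical [CG, CD].

Blow-up with positive probability from arbitrary data is known for the stochastic Schrödinger equation [dBD], the corotational harmonic map flow [Hoc] and corotational wave maps [GHL]. In these works the noise is regular in space, and the last two use symmetry to reduce to a scalar equation.

### New results

**Theorem A.** For every $X_0\in\mathcal S$ and every $t>0$,
$$\mathbb P(\zeta(X_0)\le t)>0.$$
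Consequently $X$ has no invariant probability measure on $\mathcal S$.

**Theorem B.** There are smooth maps $g_\lambda:\mathbb T^3\to G$, indexed by $\lambda\in\{2^{-k}:k\ge0\}$, such that for every $K<\infty$,
$$\lim_{\lambda\to0}\ \inf_{\Sigma(X_0)\le K}\mathbb P\big(\zeta(g_\lambda\cdot X_0)\le\lambda^2\big)=1.$$

Theorem A settles global existence for the three-dimensional SPDE in the negative, even for $X_0=0$. By Theorem B, every gauge orbit contains data for which blow-up is nearly certain and nearly immediate.

The singularities we construct are gauge singularities. Global existence of the orbit process is not decided here. Our results show that any global theory in three dimensions must allow changes of gauge.

### Method

We follow the scheme of Hocquet [Hoc]. One finds an open set of data for which harmonic map blow-up survives the noise, and then steers the solution into that set. We apply this scheme to the gauge transformation that couples two solutions of (1.1). It solves

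$$g^{-1}\partial_tg=\partial_j(g^{-1}\partial_jg)+[B_j,g^{-1}\partial_jg],\tag{1.2}$$

where $B$ is the gauge field of the first solution.

Hocquet obtains stability from a scalar comparison principle, which is unavailable here. The energy argument of [CD] also fails, because $B$ has regularity below $-1/2$. We replace them with three ingredients:

1. Maps of entropy below $1$ satisfy a coercivity inequality, in which the tension controls $\int|\nabla v|^4$.
2. There are topologically nontrivial maps with entropy close to $\sqrt{3/\pi}<1$.
3. An $L^4$ bound on $\nabla g$ suffices to control the rough term in (1.2).

## 2. Notation and cited results

Let $P_t$ be the heat semigroup, $p_t$ the heat kernel of $\mathbb R^3$, and $\mathcal If(t)=\int_0^tP_{t-s}f(s)\,ds$. Functions on $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$ are identified with periodic functions. The scale $r$ always ranges over $\mathcal D=\{2^{-j/2}:j\ge0\}$. For $\beta>0$ we use the Hölder–Besov norm
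$$\|\varphi\|_{-\beta}=\sup_r r^\beta\|P_{r^2}\varphi\|_\infty.$$

For a metric space $F$, let $F^{\rm sol}$ be the space of continuous paths with possible blow-up from [CCHS22, §1.5.1]. We use two of its properties. A path with finite lifetime is unbounded. Convergence implies uniform convergence on compact subintervals of the life interval of the limit.

We take $\chi$ non-anticipative and even in space, and put $\Psi^\varepsilon=\mathcal I(\chi^\varepsilon*\xi)$. We use the following facts from [CCHS24].

**(F1) State space** (§§2, 3 and 5 there). Smooth fields are dense in $\mathcal S$, and smooth gauge transformations act by homeomorphisms. One has $\|X\|_{-1/2-\kappa_0}\lesssim\Sigma(X)$. The parameters of $\mathcal S$ may be chosen to make $\kappa_0>0$ arbitrarily small, and we fix $\kappa_0\le10^{-4}$.

For small $\kappa_1\in(0,1/8)$, addition $\mathcal S\times C^{-2\kappa_1}\to\mathcal S$ is continuous and bounded on bounded sets. The processes $\Psi^\varepsilon$ converge in probability in $C([0,1];\mathcal S)$.

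**(F2) Local existence** (Theorem 1.7 and §7). The solutions $X^\varepsilon$ converge in probability in $\mathcal S^{\rm sol}$. The limit is a Markov process and does not depend on $\chi$.

**(F3) Short-time bounds** (§5, in particular the proof of Theorem 5.1). Given $K,\theta>0$, there are $T_0\in(0,1]$ and $K'$ with the following property. If $\Sigma(X_0)\le K$ and $\varepsilon$ is small, then with probability at least $1-\theta$ the solution $X^\varepsilon$ exists on $[0,T_0]$ and satisfies there

$$\Sigma(X^\varepsilon(t))+\Sigma(\Psi^\varepsilon(t))+t^{1/2}\|X^\varepsilon(t)-\Psi^\varepsilon(t)\|_{-\kappa_1}\le K'.\tag{2.1}$$

For fixed $\varepsilon$, it is smooth for $t>0$, and $\|X^\varepsilon(t)\|_\infty=O(t^{-1/4-\kappa_0/2})$.

On the same event the BPHZ model has norm at most $K'$, and $X^\varepsilon$ is the reconstruction $\mathcal R\mathbf X$ of a modelled distribution. This modelled distribution has lowest degree $-1/2-\kappa_2$ and order $\bar\gamma\in(3/2+\kappa_2,2)$, with $\kappa_2>0$ small. For $s>0$, its norm on $[s,T_0]$ is bounded in terms of $s$ and $K'$.

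Modulo polynomials, $\mathbf X$ is the abstract integral of $\mathcal N(\mathbf X)+\mathring C\mathbf X+\Xi$, where $\mathring C$ is the finite part of $C^\varepsilon$. Every modelled distribution satisfying this algebraic relation obeys the renormalisation identity (see also [BCCH])

$$\mathcal R(\mathcal N(\mathbf X)+\mathring C\mathbf X)=\mathcal N(\mathcal R\mathbf X)+C^\varepsilon\mathcal R\mathbf X.\tag{2.2}$$

**(F4) Gauge covariance** (Theorems 1.9 and 6.1; see also [CS26, §1]). Let $g_0$ be smooth, and let $g^\varepsilon$ solve (1.2) with $B=A^\varepsilon$ and $g^\varepsilon(0)=g_0$. The pair $(g^\varepsilon\cdot X^\varepsilon,g^\varepsilon)$ solves a closed system. For some $\varrho\in(1/2,1)$, the maximal solution of this system converges in probability in $(\mathcal S\times C^\varrho(\mathbb T^3,G))^{\rm sol}$. The limit has the law of a pair whose first component agrees, during the lifetime of the pair, with the solution started from $g_0\cdot X_0$.

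## 3. Maps of entropy below one

Equation (1.2) does not involve a metric on $G$, so we may choose one. Scale the Hilbert–Schmidt product on $\mathbb C^{n\times n}$ so that
$$\max\{\|\mathrm{ad}_a\|_{\rm op}:a\in\mathfrak g,\ |a|=1\}=2.$$
The sectional curvatures $\frac14|[a,b]|^2$ of $G$ are then at most $1$.

Every $a$ is conjugate into a Cartan subalgebra, so the maximum is attained along the coroot of a longest root. The associated homomorphism $\iota:SU(2)\to G$ is therefore an isometric immersion of the unit sphere $S^3$ (compare [Hel]).

The tension $\tau(v)$ of a map $v$ into $G$ is the tangential part of $\Delta v$. Define a translation-invariant norm by
$$[\![\varphi]\!]^2=\sup_{x,\ 0<s\le1}sP_s|\varphi|^2(x).$$
We call $[\![\nabla v]\!]^2$ the entropy of $v$ (compare [Str, BKS]). On a cube $Q$ of side $\ell\le1$ we have $\int_Q|\varphi|^2\lesssim\ell\,[\![\varphi]\!]^2$.

**Lemma 3.1.** A nonconstant harmonic map from $S^2$ or $\mathbb R^2$ to $G$ has $\int|\nabla v|^2\ge8\pi$.

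*Proof.* A finite-energy harmonic map on $\mathbb R^2$ extends to $S^2$, and a harmonic sphere is a branched conformal minimal immersion [SU]. By the Gauss equation its curvature is at most $1$. By Gauss–Bonnet its area is at least $4\pi$. Finally, $\int|\nabla v|^2$ is twice the area. ∎

The next proof adapts the slicing argument of Lin [Lin].

**Lemma 3.2.** A smooth harmonic map $v:\mathbb R^3\to G$ with $\sup_{s>0}sP_s|\nabla v|^2(0)<1$ is constant.

*Proof.* Write $x=e^\sigma\omega$ with $\omega\in S^2$, and set
$$\mu(\sigma)=e^{-\sigma}\int_{|x|<e^\sigma}|\nabla v|^2,\qquad d(\sigma)=\int_{S^2}|\partial_\sigma v|^2.$$
The Pohozaev identity gives $\int_{S^2}|\nabla_\omega v|^2=\mu+d$ and $\mu'=2d$. By hypothesis $\mu$ is bounded, so it increases to a limit $\mu_\infty$. Integrating by parts in the radius gives $sP_s|\nabla v|^2(0)\to\mu_\infty/8\pi$ as $s\to\infty$. Hence $\mu_\infty<8\pi$. Suppose that $\mu_\infty>0$.

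Since $d$ is integrable, the weak maximal inequality gives $\sigma_k\to\infty$ with
$$\sup_{0<\rho\le1}\rho^{-1}\int_{|\sigma-\sigma_k|<\rho}d(\sigma)\,d\sigma\to0.\tag{3.1}$$
The slices $v(\sigma_k,\cdot)$ have energy tending to $\mu_\infty$. Thus $M_k=\max|\nabla_\omega v(\sigma_k,\cdot)|$ is bounded below. Put $\rho_k=c/M_k$, with $c>0$ small and fixed.

Let $\phi$ be a cutoff on $S^2$ at scale $\rho_k$ about any point. Testing the equation with $\phi\,\partial_\sigma v$ gives
$$\frac12\frac{d}{d\sigma}\int\phi\,(|\partial_\sigma v|^2-|\nabla_\omega v|^2)=-\int\phi|\partial_\sigma v|^2+\int\partial_\sigma v\cdot(\nabla_\omega\phi\cdot\nabla_\omega v).$$
Integrate from $\sigma_k$, average in $\sigma$, and use (3.1) with Cauchy–Schwarz. This yields
$$\rho_k^{-1}\int_{|\sigma-\sigma_k|<\rho_k}\int\phi\,(|\partial_\sigma v|^2+|\nabla_\omega v|^2)\le Cc^2+o(1).$$

The small-energy regularity theorem [Sch, Theorem 2.2] and elliptic estimates now bound all derivatives of $v$ at scale $\rho_k$ near the slice. Interpolating with (3.1), we find that $\rho_k|\partial_\sigma v|+\rho_k^2|\partial_\sigma^2v|\to0$ uniformly on the slice.

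Pass to a subsequence. If $M_k$ is bounded, the slices converge smoothly to a harmonic map on $S^2$. If $M_k\to\infty$, their rescalings about a maximum point converge locally smoothly to a harmonic map on $\mathbb R^2$. In both cases the limit is nonconstant and has energy at most $\mu_\infty<8\pi$. This contradicts Lemma 3.1. ∎

**Proposition 3.3 (coercivity).** For each $\Lambda<1$ there is $C$ with the following property. If $v:\mathbb R^3\to G$ is smooth and $[\![\nabla v]\!]^2\le\Lambda$, then for every cube $Q$ of side $\ell\le1$,
$$\int_Q|\nabla v|^4\le C\int_{3Q}\big(|\tau(v)|^2+\ell^{-2}|\nabla v|^2\big).$$

*Proof.* The hypothesis is preserved by $v\mapsto v(x_0+\ell\,\cdot)$, so we take $\ell=1$.

*Step 1: if $\int_{3Q}|\tau(v)|^2\le27$, then $\int_{2Q}|\nabla v|^4\le C$.* Suppose a sequence $v_k$ violates this. The functions
$$\rho_k(x)=\sup\Big\{\rho\le1:\rho\int_{|y-x|<\rho}|\nabla v_k|^4\le1\Big\}$$
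are positive and 1-Lipschitz, and $\min_{2Q}\rho_k\to0$. Let $x_k$ maximise $\operatorname{dist}(x,\partial(3Q))/\rho_k(x)$ on $3Q$, and put $\tilde v_k=v_k(x_k+\rho_k(x_k)\,\cdot)$.

Then $\nabla\tilde v_k$ is bounded in $L^4_{\rm loc}(\mathbb R^3)$ and $\int_{|x|<1}|\nabla\tilde v_k|^4=1$. Also $\tau(\tilde v_k)\to0$ in $L^2_{\rm loc}$. Since $|\Delta v-\tau(v)|\lesssim|\nabla v|^2$, the sequence is bounded in $H^2_{\rm loc}$. A subsequence therefore converges in $W^{1,4}_{\rm loc}$.

The limit is nonconstant, continuous and weakly harmonic, hence smooth. By Fatou's lemma it satisfies the hypothesis of Lemma 3.2, a contradiction.

*Step 2: the proposition holds if $\int_{3Q}|\tau(v)|^2\le27$.* Put $\mu^2=\int_{3Q}(|\tau(v)|^2+|\nabla v|^2)$, so that $\mu\lesssim1$. For cubes $Q'\Subset Q''\subset2Q$, the interior $H^2$ estimate gives
$$\|\nabla v\|_{L^6(Q')}\lesssim\mu+\|\nabla v\|_{L^4(Q'')}^2.$$
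We also have $\|\nabla v\|_4^4\le\|\nabla v\|_2\|\nabla v\|_6^3$. With Step 1, these inequalities give $\int_{\frac32Q}|\nabla v|^4\lesssim\mu$. Applying them again gives $\int_Q|\nabla v|^4\lesssim\mu^{5/2}\lesssim\mu^2$.

*Step 3: the general case.* Consider dyadic subcubes $Q'$ of the 27 unit cubes forming $3Q$. Call $Q'$ *heavy* if $\ell(Q')\int_{Q'}|\tau(v)|^2>1$. There are finitely many heavy cubes, and the minimal ones are disjoint. Summing over their ancestors gives
$$\sum_{\rm heavy}\ell(Q')^{-1}\le2\sum_{\text{minimal heavy}}\ell(Q')^{-1}\le2\int_{3Q}|\tau(v)|^2.$$

Call a dyadic cube $Q'\subset Q$ *good* if none of the 27 cubes forming $3Q'$ is heavy. If $Q$ is good, Step 2 applies. Otherwise, partition $Q$ into maximal good cubes $Q'$. By Step 1 and scaling, each satisfies $\int_{Q'}|\nabla v|^4\lesssim\ell(Q')^{-1}$.

The parent of each such $Q'$ equals or touches a heavy cube of side $2\ell(Q')$. Each heavy cube arises in this way at most $27\cdot8$ times. Summing proves the result. ∎

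For $v:\mathbb T_L\to G$ put
$$\deg v=\int\big\langle v^{-1}\partial_1v,\,[v^{-1}\partial_2v,v^{-1}\partial_3v]\big\rangle\,dx.$$
This is the integral of the pull-back of the closed Cartan 3-form, so it is a homotopy invariant. Clearly $|\deg v|\lesssim\int|\nabla v|^3$.

**Lemma 3.4.** There is $d_0>0$ with the following property. For every $e_0\in(0,1)$ there is a smooth $g_*:\mathbb R^3\to G$, equal to $1$ for $|x|\ge1/4$, whose $L$-periodic extension satisfies, for every integer $L\ge1$,
$$\int_{\mathbb T_L}|\nabla g_*|^2\le e_0,\qquad|\deg g_*|=d_0,\qquad\sup_{x,\ 0<s\le2}sP_s|\nabla g_*|^2(x)\le0.98.$$

*Proof.* Let $v:\mathbb R^3\to S^3$ be inverse stereographic projection, with $v(\infty)=1$. Then $|\nabla v|^2=12(1+|x|^2)^{-2}$ is radially decreasing, so $P_s|\nabla v|^2$ is largest at the origin. For every $s>0$, Cauchy–Schwarz gives
$$\begin{aligned}sP_s|\nabla v|^2(0)&=\frac6{\sqrt{\pi s}}\int_0^\infty\frac{\rho^2e^{-\rho^2/4s}}{(1+\rho^2)^2}\,d\rho\\&\le\frac6{\sqrt{\pi s}}\Big(\int_0^\infty\frac{\rho^3\,d\rho}{(1+\rho^2)^4}\Big)^{1/2}\Big(\int_0^\infty\rho e^{-\rho^2/2s}\,d\rho\Big)^{1/2}.\end{aligned}$$
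The last two integrals equal $1/12$ and $s$. The bound is therefore $\sqrt{3/\pi}<0.978$.

Cut $v$ off in exponential coordinates on $\rho\le|x|\le2\rho$. The gradient there is $O(\rho^{-2})$, so the bound increases by $O(\rho^{-2})$. Fix $\rho$ large and compose with $\iota$. The result has nonzero degree, because $\iota$ pulls the Cartan form back to a nonzero multiple of the volume form.

Finally, shrink the map by a dilation. The degree and the bound are unchanged, and the energy tends to zero. At any point $x$, all periodic copies but at most one are at distance at least $1/4$. For $s\le2$, these copies contribute at most a constant times the energy. ∎

## 4. The rough term

Fix the exponents
$$\kappa=10^{-3},\quad\alpha=\tfrac12+\kappa,\quad\nu=\tfrac1{20},\quad\gamma=\tfrac7{13},\quad p=\tfrac{13}5,\quad q=\tfrac{100}{19}.$$
They satisfy $1/p=(1+\gamma)/4$, $5/q=1-\nu$ and $\alpha<\gamma<1-\alpha+\nu$. In Sections 4 and 5, quantitative bounds are uniform in the integer $L\ge1$.

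### A commutator identity

We use controlled expansions [Gub] in the semigroup form of [OW]. Write $\delta_y\varphi=\varphi(\cdot+y)-\varphi$, and
$$B_r=P_{r^2}B,\qquad\operatorname{Com}_r(Y,B)=P_{r^2}(YB)-YB_r.$$
For continuous $Y,Z,\Theta,B$ on $\mathbb T_L$, put $E_r=\operatorname{Com}_r(\Theta,B)$ and $R_y=\delta_yY-Z\,\delta_y\Theta$. Then

$$\operatorname{Com}_r(Y,B)-ZE_r=\sum_{\rho\in\mathcal D,\ \rho<r}P_{r^2-2\rho^2}\int p_{\rho^2}(y)\big\{R_y\,B_\rho(\cdot+y)+\delta_yZ\,E_\rho(\cdot+y)\big\}\,dy.\tag{4.1}$$

To see this, set $U_\rho=YB_\rho+ZE_\rho$. The integral equals $P_{\rho^2}U_\rho-U_{\sqrt2\rho}$. The sum thus telescopes, and $U_\rho\to YB$ as $\rho\to0$.

Taking $Z=0$ gives

$$\|\operatorname{Com}_r(Y,B)\|_\infty\lesssim r^{\beta'-\beta}[Y]_{C^{0,\beta'}}\|B\|_{-\beta},\qquad0<\beta<\beta'\le1.\tag{4.2}$$

### Decomposition of the solution

Let $B:(0,1]\times\mathbb T_L\to\mathfrak g^3$ be smooth, with $\sup_tt^{\alpha/2}\|B(t)\|_\infty<\infty$. This supremum is used only qualitatively. From now on $\Theta=\nabla\mathcal IB$, and $E_r=\operatorname{Com}_r(\Theta,B)$ includes all pairs of components. We say that $B$ has **size at most $\delta$** if

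$$\sup_t\|B(t)\|_{-\alpha}\le\delta,\qquad\sup_rr^{2\kappa}\|E_r\|_{L^{1/(2\kappa)}_tL^\infty_x}\le\delta.\tag{4.3}$$

Equation (1.2) reads
$$(\partial_t-\Delta)g=N+YB,\qquad N=-\partial_jg\,g^{-1}\partial_jg,\qquad YB=g[B_j,g^{-1}\partial_jg].$$
Here $Y=\Gamma(g)\nabla g$ for a smooth tensor $\Gamma$, and we suppress contractions. The term $N$ is normal to $G$, because $g^{-1}N$ is Hermitian.

For smooth initial data, the usual contraction argument gives a maximal $G$-valued solution. It is continuous in $C^1$ and smooth for $t>0$. Either it exists on $[0,1]$, or $\|\nabla g(t)\|_\infty$ is unbounded as $t$ increases to a time $T_g\le1$.

Fix an interval of existence $[0,T]$ and write
$$g=u+w,\qquad u=P_tg(0)+\mathcal IN,\qquad w=\mathcal I(YB).$$
Unless a time is specified, Lebesgue norms are over $[0,T]\times\mathbb T_L$. For a space-time shift $z=(s,y)$, put $|z|=|s|^{1/2}+|y|$. Norms of increments $\delta_z$ are taken where both points lie in the domain.

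Let $K_r(t,x)=\mathbf 1_{(2r^2,4r^2]}(t)\,p_{t-r^2}(x)$ and $H_r=\operatorname{Com}_r(Y,B)$. Since $\mathcal If=\sum_rK_r*P_{r^2}f$ on $[0,1]$, we have

$$w=w'+w'',\qquad w'=\sum_rK_r*(YB_r),\qquad w''=\sum_rK_r*H_r.\tag{4.4}$$

For $j\in\{0,1\}$, $2\le b'\le b$ and $c'\le c$, Young's inequality gives

$$\|\nabla^jK_r*\varphi\|_{L^b_tL^c_x}\lesssim r^{2-j-2(1/b'-1/b)-3(1/c'-1/c)}\|\varphi\|_{L^{b'}_tL^{c'}_x}.\tag{4.5}$$

Applying $\delta_z$ on the left gains a factor $\min(1,|z|/r)$. The condition $b'\ge2$ ensures this despite the jumps of $K_r$ in time.

**Lemma 4.1.** Let $a\in\{p,\infty\}$ and $1/\tilde a=1/a+2\kappa$. Put
$$D_a=\|\nabla g\|_a+\sup_z\frac{\|\delta_z\nabla u\|_a}{|z|^\gamma}+\sup_z\frac{\||\delta_zg||\nabla g|\|_a}{|z|^\nu}+\sup_y\frac{\||\delta_yg||\nabla g|\|_a}{|y|^\gamma},$$
where $y$ ranges over spatial shifts. Suppose $B$ has size at most $\delta$, with $\delta$ small depending only on $G$. Then
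$$J:=\sup_rr^{2\kappa}\|H_r\|_{L^{\tilde a}_tL^a_x}\lesssim\delta D_a,$$
and
$$\|\delta_z\nabla w'\|_a\lesssim\delta\|\nabla g\|_a|z|^{1-\alpha},\qquad\|\delta_z\nabla w''\|_a\lesssim J|z|^{1-6\kappa}.\tag{4.6}$$

*Proof.* We first check that $J$ is finite. The forcing of $g$ is $O(t^{-\alpha/2})$, so $Y(t)$ is bounded in $C^{1-\alpha}$. By interpolation, $\|B(t)\|_{-(1-\alpha-\kappa)}=O(t^{-3\kappa/2})$, which belongs to $L^{1/(2\kappa)}_t$. Now (4.2) gives $J<\infty$.

The bounds (4.6) follow by summing (4.5) over $r$.

Define $Z$ by $Z\,\delta_y\Theta=\Gamma(g)(Y\delta_y\Theta)$. Both $Y$ and $Z$ are smooth functions of $g$ multiplied by $\nabla g$. Hence (4.6) gives
$$\|\delta_zY\|_a+\|\delta_zZ\|_a\lesssim(D_a+J)|z|^\nu.\tag{4.7}$$
For $|z|\ge1$ this follows directly from $\|Y\|_a+\|Z\|_a\lesssim D_a$.

Next, the remainder is
$$R_y=\delta_y\Gamma(g)\,\nabla g(\cdot+y)+\Gamma(g)\big\{\delta_y\nabla u+\delta_y\nabla w''+(\delta_y\nabla w'-Y\delta_y\Theta)\big\}.$$
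At a point $z_0$, the expression in round brackets equals
$$\sum_r\int\delta_y\nabla K_r(z)\,\big(Y(z_0-z)-Y(z_0)\big)\,B_r(z_0-z)\,dz,$$
where $B=0$ at negative times. By (4.3) and (4.7), its $L^a$ norm is at most a constant times
$$\delta(D_a+J)\Big(\sum_{r\ge|y|}|y|r^{\nu-\alpha}+\sum_{r<|y|}r^{1-\alpha}|y|^\nu\Big)\lesssim(D_a+J)|y|^{1-\alpha+\nu}.$$
Thus $\|R_y\|_a\lesssim(D_a+J)|y|^\gamma$ for $|y|\le1$. The same bound holds for $|y|\ge1$, since $\|\Theta\|_\infty\lesssim\delta$.

Insert these bounds in (4.1) and apply Hölder's inequality in time:
$$\|H_r\|_{L^{\tilde a}_tL^a_x}\lesssim\delta D_ar^{-2\kappa}+\delta(D_a+J)\sum_{\rho<r}(\rho^{\gamma-\alpha}+\rho^{\nu-2\kappa}).$$
Therefore $J\lesssim\delta(D_a+J)$, and for small $\delta$ we absorb $J$. ∎

## 5. Blow-up under rough perturbations

**Theorem 5.1.** There are a map $g_*$ as in Lemma 3.4 and constants $\delta,C>0$ with the following property. For every integer $L\ge1$ and every $B$ of size at most $\delta$, the solution of (1.2) with $g(0)=g_*$ blows up at a time $T_g<1$. Moreover, for $T<T_g$,

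$$\sup_{t\le T}\|\nabla g(t)\|_\infty\le C\Big(1+\sup_{0<t\le T}\|(g\cdot B)(t)\|_{-2/3}\Big)^9.\tag{5.1}$$

*Proof.* Put
$$\|w\|_*=\|w\|_\infty+\sup_z|z|^{-\nu}\|\delta_zw\|_\infty+\|\nabla w\|_p+\|\nabla w\|_q+\sup_{t\le T}[\![\nabla w(t)]\!].$$
We make the bootstrap assumption

$$\|w\|_*\le1,\qquad\|\nabla g\|_p+\|\nabla g\|_4\le1,\qquad\sup_{t\le T}[\![\nabla g(t)]\!]^2\le0.99.\tag{5.2}$$

These quantities are continuous in $T$, and (5.2) holds for small $T$. We show that it improves strictly when $e_0$ and $\delta$ are small. In Steps 1–5, constants depend only on $G$.

**Step 1: $\|w\|_*\lesssim\delta$.** By (5.2), $\|N\|_2+\|u\|_\infty+\|\nabla u\|_4\lesssim1$. The energy estimate for the heat equation gives $\|\partial_tu\|_2+\|\nabla^2u\|_2\lesssim1$. Hence $\|\delta_z\nabla u\|_2\lesssim|z|$, and interpolation with $L^4$ gives $\|\delta_z\nabla u\|_p\lesssim|z|^\gamma$.

For spatial shifts $y$ and time shifts $s$, interpolation with $L^\infty$ gives
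$$\|\delta_yg\|_{4/\gamma}\lesssim|y|^\gamma,\qquad\|\delta_su\|_{4/\gamma}\lesssim|s|^{\gamma/2}.$$
Pair these with $\nabla g\in L^4$, and pair $|\delta_sw|\le|s|^{\nu/2}$ with $\nabla g\in L^p$. We obtain $D_p\lesssim1$.

Lemma 4.1 now gives $\|H_r\|_{L^{\tilde p}_tL^p_x}\lesssim\delta r^{-2\kappa}$. We also have $|YB_r|\lesssim\delta r^{-\alpha}|\nabla g|$. By (4.5), each summand in (4.4) is $O(\delta r^e)$, with $e$ as follows.

| Norm | $e$ for $w'$ | $e$ for $w''$ |
|---|---|---|
| $L^\infty$ | $3/4-\alpha$ | $2-5/p-6\kappa$ |
| gradient in $L^p$ | $1-\alpha$ | $1-6\kappa$ |
| gradient in $L^q$ | $3/4-\alpha-\nu$ | $2-5/p-6\kappa-\nu$ |
| gradient in $\sup_t[\![\cdot]\!]$ | $1-\alpha$ | $2-5/p-6\kappa$ |

In the last row we used Minkowski's inequality for $w'$, and $[\![\varphi]\!]\lesssim\|\varphi\|_{L^3(\mathbb T_L)}$ for $w''$. Since $2-5/p-6\kappa>0.07$, all entries are positive and those in the first row exceed $\nu$. Summing over $r$ proves the claim.

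**Step 2: approximate harmonic map flows.** Let $\Pi$ be the nearest-point projection onto $G$. For a constant matrix $c$ with $|c|\le\|w\|_\infty$, set
$$v=\Pi(u+c)=\Pi(g-(w-c)),\qquad F=\partial_tv-\tau(v).$$
Then $F$ is the tangential part, at $v$, of
$$D\Pi(u+c)N-D^2\Pi(u+c)(\partial_ju,\partial_ju).$$
This tangential part vanishes when $(u+c,\nabla u)$ is replaced by $(g,\nabla g)$. Therefore

$$|F|\lesssim|w-c||\nabla g|^2+|\nabla w||\nabla g|+|\nabla w|^2,\qquad|\nabla v-\nabla g|\lesssim\delta|\nabla g|+|\nabla w|.\tag{5.3}$$

In particular $\|F\|_2\lesssim\delta$. Also $\nabla v-\nabla g$ is $O(\delta)$ in $L^p$, in $L^4$ and in $\sup_t[\![\cdot]\!]$. So Proposition 3.3 applies to each $v(t)$, with $\Lambda=0.995$.

For a spatial cutoff $\phi$, integration by parts gives

$$\frac d{dt}\int\phi^2|\nabla v|^2+\int\phi^2|\tau(v)|^2\le C\int\big(\phi^2|F|^2+|\nabla\phi|^2|\nabla v|^2\big).\tag{5.4}$$

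**Step 3: a bound at all scales.** A cylinder of size $\ell\le1$ is a set $\mathcal C=I\times Q$, where $Q$ is a cube of side $\ell$ and $I\subset[0,T]$ is an interval of length at most $\ell^2$. Let
$$\mathcal M=\sup_{\mathcal C}\ \ell^{-1}\int_{\mathcal C}|\nabla g|^4,$$
which is finite because $\nabla g$ is bounded. By Hölder's inequality and Step 1,
$$\ell^{-1}\int_{\mathcal C}|\nabla w|^4\lesssim\delta^4\ell^{4\nu}.\tag{5.5}$$

Take $c=0$. Use (5.4) with $\phi=1$ on $3Q$ and $\phi$ supported in $5Q$. The entropy bound gives $\int_{5Q}|\nabla v(t)|^2\lesssim\ell$. Then Proposition 3.3, (5.3) and (5.5) give
$$\ell^{-1}\int_{\mathcal C}|\nabla v|^4\lesssim1+\ell^{-1}\int_{I\times5Q}|F|^2\lesssim1+\delta^2\mathcal M.$$
Since $|\nabla g|\lesssim|\nabla v|+|\nabla w|$, we conclude that $\mathcal M\lesssim1$.

**Step 4: the entropy bound improves.** Fix $t_1\le T$, a point $x_0$ and $s\in(0,1]$. Put $t_0=t_1+s$, and now choose $c=w(t_1,x_0)$. This choice makes the errors summable over scales.

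Write $k=p_{t_0-t}(x-x_0)$ and $b=\tau(v)+\nabla\log k\cdot\nabla v$. Struwe's monotonicity computation [Str], with the forcing retained, reads
$$\frac d{dt}\Big[(t_0-t)\int_{\mathbb R^3}|\nabla v|^2k\Big]=-2(t_0-t)\int(b+F)\cdot b\,k\le\frac{t_0-t}2\int|F|^2k.$$

For dyadic $\ell$, cover the part of $[0,t_1]\times\mathbb R^3$ where $t_0-t\asymp\ell^2$ by cylinders of size $\ell$. On a cylinder at distance about $j\ell$ from $x_0$,
$$(t_0-t)k\lesssim\ell^{-1}e^{-j^2/C},\qquad|w-c|\lesssim\delta(1+j)^\nu\ell^\nu.$$
By (5.3), (5.5) and Step 3, such a cylinder satisfies
$$\ell^{-1}\int_{\mathcal C}|F|^2\lesssim\delta^2(1+j)^{2\nu}\ell^{2\nu}.$$
Summing over cylinders and scales, the total error is $O(\delta^2)$.

We have $t_0\le2$ and $|\nabla v(0)|\le(1+C\delta)|\nabla g_*|$. Hence Lemma 3.4 gives $sP_s|\nabla v(t_1)|^2(x_0)\le0.98+C\delta$. By Step 2,
$$\sup_{t\le T}[\![\nabla g(t)]\!]^2\le0.98+C\delta.$$

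**Step 5: closing the bootstrap, and blow-up.** Take $c=0$. Apply (5.4) on $\mathbb T_L$ with $\phi=1$, and sum Proposition 3.3 over unit cubes:
$$\sup_{t\le T}\int|\nabla v(t)|^2+\int_0^T\!\!\int|\nabla v|^4\lesssim e_0+\delta^2.$$
Hence $\|\nabla g\|_p+\|\nabla g\|_4\lesssim(e_0+\delta^2)^{1/4}$. For small $e_0$ and $\delta$, all three inequalities in (5.2) have improved strictly. So (5.2) holds on every interval of existence.

The maps $v(t)$ are homotopic to $v(0)=g_*$. Thus, at every time,
$$d_0^2\lesssim\Big(\int|\nabla v|^3\Big)^2\le\int|\nabla v|^2\int|\nabla v|^4.$$
Integrating in time gives $Td_0^2\lesssim(e_0+\delta^2)^2$. Fix $e_0$ and $\delta$ so small that this forces $T\le1/2$. Then $T_g\le1/2$.

**Step 6: proof of (5.1).** Constants may now depend on $g_*$. Put $M=1+\|\nabla g\|_\infty$. Since $|N|\lesssim M^2$, heat kernel estimates give
$$|\delta_z\nabla u|\lesssim M^2\min(1,|z|^{9/10}),\qquad|\delta_zu|\lesssim\min(1,M^2|z|)\le M|z|^\nu.$$
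Together with $\|w\|_*\le1$ and $|\delta_yg|\lesssim M|y|^\gamma$, this gives $D_\infty\lesssim M^2$. Lemma 4.1 then implies
$$\|\nabla g-P_{r^2}\nabla g\|_\infty\lesssim Mr^{1-\alpha}+M^2r^{9/10}.$$

Let $K$ denote the bracket in (5.1). We have $\nabla g=gB-(g\cdot B)g$. So (4.2), with $\beta'=1$ and $\beta=2/3$, gives
$$\|P_{r^2}\nabla g\|_\infty\lesssim K(r^{-2/3}+Mr^{1/3}).$$
Choosing $r\asymp M^{-4/3}$ yields $M\lesssim KM^{8/9}$, which is (5.1). ∎

## 6. Proof of Theorem B

Fix $g_*$ and $\delta$ from Theorem 5.1. For $\lambda=2^{-k}$, take $L=1/\lambda$ and define $g_\lambda(x)=g_*(x/\lambda)$ on $\mathbb T^3$.

**Lemma 6.1.** Given $K,\theta>0$, there is $\lambda_0>0$ with the following property. Let $\lambda\le\lambda_0$ and $\Sigma(X_0)\le K$, and let $\varepsilon$ be small. With probability at least $1-2\theta$, the solution $X^\varepsilon$ exists on $[0,\lambda^2]$ and
$$B(t,x)=\lambda A^\varepsilon(\lambda^2t,\lambda x)$$
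has size at most $\delta$.

*Proof.* We drop $\varepsilon$ from the notation and keep only the $\mathfrak g^3$ components. It suffices to bound the two quantities in (4.3) for $A$ on $[0,T_0]\times\mathbb T^3$, by a constant depending on $K$ and $\theta$. Indeed, rescaling multiplies these bounds by $\lambda^{1-\alpha}$ and $\lambda^{1-6\kappa}$ respectively.

Work on the event in (F3). The first bound follows from (2.1).

For the second, write $A=\Psi+W$. By (2.1), $\|W(t)\|_{-1/2-\kappa_0}\lesssim1$ and $\|W(t)\|_{-1/4}\lesssim t^{-1/2}$. Interpolation and the Schauder estimate give
$$\|W(t)\|_{-1/2+2\kappa_0}+\|\nabla\mathcal IW(t)\|_{C^{1/2+2\kappa_0}}\lesssim t^{-6\kappa_0},\qquad\|\nabla\mathcal IA(t)\|_{C^{1/2-\kappa_0}}\lesssim1.$$
By (4.2), both $\operatorname{Com}_r(\nabla\mathcal IA,W)$ and $\operatorname{Com}_r(\nabla\mathcal IW,\Psi)$ are $O(t^{-6\kappa_0})$, uniformly in $r$. This function belongs to $L^{1/(2\kappa)}_t$.

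It remains to bound $e_r=\operatorname{Com}_r(\nabla\mathcal I\Psi,\Psi)$. Its mean is constant in space. The reflection $\Psi(t,x)\mapsto\Psi(t,-x)$ preserves the law of $\Psi$ and reverses the sign of this mean. So the mean is zero, and $e_r$ lies in the second Wiener chaos.

For $k,l\in2\pi\mathbb Z^3$, uniformly in $\varepsilon$ and $t\le1$,
$$\mathbb E|\widehat\Psi(t,k)|^2\lesssim\langle k\rangle^{-2},\qquad\mathbb E|\widehat{\nabla\mathcal I\Psi}(t,l)|^2\lesssim\langle l\rangle^{-4}.$$
Wick's formula and Cauchy–Schwarz give
$$\mathbb E|\langle\nabla\rangle^\kappa e_r(t,x)|^2\lesssim\sum_{k,l}\frac{\langle k+l\rangle^{2\kappa}\big(e^{-r^2|k+l|^2}-e^{-r^2|k|^2}\big)^2}{\langle k\rangle^2\langle l\rangle^4}\lesssim r^{-2\kappa}.$$

To verify the last inequality, split the sum at $|l|=1/r$. For $|l|\le1/r$, bound the difference of exponentials by $Cr|l|e^{-cr^2|k|^2}$. For $|l|>1/r$, treat the two exponentials separately. In both regions use $\sup_l\sum_k\langle k\rangle^{-2}e^{-cr^2|k+l|^2}\lesssim1/r$.

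Hypercontractivity and Sobolev embedding now give $(\mathbb E\|e_r(t)\|_\infty^m)^{1/m}\lesssim_m r^{-\kappa}$ for every finite $m$. Hence
$$\mathbb E\sup_rr^{2\kappa}\|e_r\|_{L^{1/(2\kappa)}_tL^\infty_x}\lesssim\sum_rr^\kappa<\infty.$$
Markov's inequality completes the proof. ∎

*Proof of Theorem B.* Fix $\lambda\le\lambda_0$ and $X_0$ with $\Sigma(X_0)\le K$. Let $\Omega_\varepsilon$ be the event in Lemma 6.1. Let $g^\varepsilon$ be as in (F4) with $g_0=g_\lambda$, and put $\bar X^\varepsilon=g^\varepsilon\cdot X^\varepsilon$.

Equation (1.2) is invariant under the rescaling in Lemma 6.1. So on $\Omega_\varepsilon$, Theorem 5.1 shows that $g^\varepsilon$ blows up in $C^1$ at a time $T^\varepsilon<\lambda^2$. It also gives, for $T<T^\varepsilon$,

$$\sup_{t\le T}\operatorname{Lip}g^\varepsilon(t)\le C_\lambda\Big(1+\sup_{t\le T}\Sigma(\bar X^\varepsilon(t))\Big)^9.\tag{6.1}$$

In particular, $\bar X^\varepsilon$ is unbounded on $[0,T^\varepsilon)$.

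By (F4), along some sequence $\varepsilon_j\to0$ the pairs converge almost surely to a pair $(\bar X,g)$. Let $\sigma$ be its lifetime. The event $\limsup_j\Omega_{\varepsilon_j}$ has probability at least $1-2\theta$, and we work on it.

First, $\sigma\le\lambda^2$. Otherwise the paths $\bar X^{\varepsilon_j}$ would eventually be bounded on $[0,\lambda^2]$.

Second, (6.1) passes to the limit for every $T<\sigma$. If $\bar X$ were bounded on $[0,\sigma)$, then $g$ would be bounded in $C^\varrho$ there. This is impossible, since the pair has finite lifetime. So $\bar X$ itself is unbounded on $[0,\sigma)$.

The equality in law in (F4) now gives $\mathbb P(\zeta(g_\lambda\cdot X_0)\le\lambda^2)\ge1-2\theta$. ∎

## 7. Proof of Theorem A

General support theorems for singular SPDEs are proved in [HS]. We need reachability in the topology of $\mathcal S$, and we prove it directly with an impulsive control.

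**Proposition 7.1.** Let $X_0\in\mathcal S$, let $U\subset\mathcal S$ be open and nonempty, and let $t>0$. Then $\mathbb P(X(t')\in U)>0$ for some $t'\in(0,t)$.

*Proof.* **Step 1: finitely many targets.** Choose a smooth $X_1\in U$. By (F1), there are $\beta>0$ and a closed set $U'\subset U$ such that
$$X_1+\psi+\varphi\in U'\qquad\text{whenever }\Sigma(\psi)\le\beta\text{ and }\|\varphi\|_{-2\kappa_1}\le2\beta.$$

Apply (F3) with $\theta=1/4$. By (F1), we can choose $s>0$ with $2s<\min(t,T_0)$ such that, for small $\varepsilon$,
$$\mathbb P\Big(\sup_{[0,2s]}\Sigma(\Psi^\varepsilon)\le\beta\Big)\ge\frac34.$$
Let $\Omega_\varepsilon$ be the intersection of this event with the event in (F3). Then $\mathbb P(\Omega_\varepsilon)\ge1/2$.

On $\Omega_\varepsilon$, the values of $X^\varepsilon-\Psi^\varepsilon$ on $[s,2s]$ lie in a fixed ball of $C^{-\kappa_1}$. This ball is precompact in $C^{-2\kappa_1}$. Hence there are deterministic smooth fields $f_1,\dots,f_m$ such that every $W$ in the ball satisfies

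$$\min_i\|W+f_i-X_1\|_{-2\kappa_1}\le\beta.\tag{7.1}$$

**Step 2: impulses.** Fix $\phi\in C_c^\infty(0,1)$ with integral $1$. For $\vartheta\in(0,s)$ put
$$h_i(t,x)=\vartheta^{-1}\phi\big((t-s)/\vartheta\big)f_i(x),\qquad t'=s+\vartheta.$$
Let $X_i^\varepsilon$ solve (1.1) with $\xi+h_i$ in place of $\xi$, and put $V_i=X_i^\varepsilon-X^\varepsilon$.

We claim that, for a small deterministic $\vartheta$ and all sufficiently small $\varepsilon$, the following holds on $\Omega_\varepsilon$. Each $X_i^\varepsilon$ exists on $[0,t']$, and

$$\sup_{[0,t']}\|V_i\|_\infty\le C,\qquad\|V_i(t')-f_i\|_\infty\le\beta.\tag{7.2}$$

For small $\varepsilon$, the function $v_i=\mathcal I(\chi^\varepsilon*h_i)$ vanishes until slightly after time $s$. Its spatial derivatives are bounded uniformly in $\vartheta$, and their time derivatives are $O(1/\vartheta)$. Also $\|v_i(t')-f_i\|_\infty\le C\vartheta+o_\varepsilon(1)$.

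We use the spaces $\mathcal D^{\bar\gamma,\eta}$ of [Hai, §6] on $(s,t']$, with weights at time $s$. Since $t-s\le\vartheta$ there, the polynomial lift $\mathbf v_i$ of $v_i$ is bounded in $\mathcal D^{\bar\gamma,0}$, uniformly in $\vartheta$. Consider
$$\mathbf V_i=\mathbf v_i+\mathcal P\mathbf 1_{t>s}\big(\mathcal N(\mathbf X+\mathbf V_i)-\mathcal N(\mathbf X)+\mathring C\mathbf V_i\big).$$
Here $\mathcal P$ is abstract heat convolution, and $\mathbf V_i$ takes values in a function-like sector.

Every term in the bracket contains $\mathbf V_i$. The most singular are $\mathbf V_i\partial\mathbf X$ and $\mathbf X\partial\mathbf V_i$. By the product and derivative rules of [Hai, §6], the bracket is Lipschitz on bounded sets as a map
$$\mathcal D^{\bar\gamma,0}\to\mathcal D^{\bar\gamma-3/2-\kappa_2,\,-3/2-\kappa_2}.$$
Its lowest degree is $-3/2-\kappa_2>-2$.

By [Hai, Theorem 7.1], $\mathcal P\mathbf 1_{t>s}$ maps the target space back to $\mathcal D^{\bar\gamma,0}$ with norm $O(\vartheta^c)$, for some $c>0$. By (F3), all constants are uniform on $\Omega_\varepsilon$. For small $\vartheta$ the contraction principle therefore gives a solution with
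$$\|\mathcal R\mathbf V_i-v_i\|_\infty\lesssim\vartheta^c.$$

Since $\mathbf v_i$ is polynomial, $\mathbf X+\mathbf V_i$ satisfies the algebraic relation in (F3). By (2.2), its reconstruction solves (1.1) with the additional force $\chi^\varepsilon*h_i$. Classical uniqueness gives $\mathcal R\mathbf V_i=V_i$, which proves (7.2).

**Step 3: the limit.** Fix this $\vartheta$. By (7.1), (7.2) and (F1), on $\Omega_\varepsilon$ at least one $X_i^\varepsilon$ belongs to
$$\mathcal A=\Big\{\text{paths }Z\text{ alive on }[0,t']:\ \sup_{[0,t']}\Sigma(Z)\le K'',\ Z(t')\in U'\Big\},$$
where $K''$ is deterministic. The set $\mathcal A$ is closed in $\mathcal S^{\rm sol}$.

By the Cameron–Martin theorem, the laws of $\xi+h_i$ and $\xi$ are equivalent. So by (F2), $X_i^\varepsilon$ converges in probability to a process $X_i^0$ whose law is equivalent to that of $X$. The portmanteau theorem gives $\sum_i\mathbb P(X_i^0\in\mathcal A)\ge1/2$. Hence $\mathbb P(X\in\mathcal A)>0$. ∎

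*Proof of Theorem A.* By Theorem B, choose $\lambda$ with $\lambda^2<t/2$ such that $\mathbb P(\zeta(Z)\le\lambda^2)\ge1/2$ for every $Z$ in
$$U=g_\lambda\cdot\{Z\in\mathcal S:\Sigma(Z)<1\}.$$
This set is open and nonempty by (F1). Proposition 7.1 gives $t'<t/2$ with $\mathbb P(X(t')\in U)>0$. By the Markov property,
$$\mathbb P(\zeta(X_0)\le t)\ge\tfrac12\,\mathbb P(X(t')\in U)>0.$$

An invariant probability measure $\mu$ on $\mathcal S$ would satisfy $\int\mathbb P(\zeta(X_0)>t)\,\mu(dX_0)=1$. This is impossible, since the integrand is everywhere less than $1$. ∎
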